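\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\large\bf MAXIMA AND MOMENTS OF MOMENTS OF THE RIEMANN ZETA FUNCTION AND THE RATIOS CONJECTURE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Riemann hypothesis and the ratios conjecture, with any fixed power saving, imply the Fyodorov-Hiary-Keating conjecture for the zeta function on the critical line. The recentred maximum over a random interval of bounded length converges in distribution. The limit is a Gumbel law shifted by the logarithm of the derivative martingale of the random Euler product, and its right tail is asymptotic to a multiple of $ye^{-2y}$. Under the same hypotheses we obtain the limit law of the partition function in the frozen phase and the asymptotics of the corresponding moments of moments.
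\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results}

Let $\tau$ be uniformly distributed on $[T,2T]$, with probability and expectation denoted by $\PP$ and $\E$. Fix a compact interval $I$ of length $|I|>0$ and put
\[
L=\log T,\qquad V_T=L(\log L)^{-3/4}.
\]
We study the maximum of $|\zeta(\frac12+\ii\tau+\ii h)|$ over $h\in I$ and the moments of moments
\[
\textnormal{MoM}_T(k,\beta)=\E\Big[\Big(\int_I|\zeta(\tfrac12+\ii\tau+\ii h)|^{2\beta}dh\Big)^k\Big].
\]
To describe the limits, let $(\chi_p)_{p\text{ prime}}$ be independent and uniform on the unit circle under a second probability $\bP$, with expectation $\bE$. Define
\[
\psi_x=-\sum_{p\le x}\log\Big(1-\frac1p\Big),\qquad
M_x(h)=\prod_{p\le x}\frac{1-1/p}{|1-\chi_pp^{-1/2-\ii h}|^2},\qquad
d_x(h)=\frac{\psi_x-\log M_x(h)}2 .
\]
We show in Section 4 that
\[
Z_I=\lim_{x\to\infty}\int_Id_x(h)M_x(h)\,dh
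\]
exists and is strictly positive almost surely.

We write RH for the Riemann hypothesis and RC for the ratios conjecture of Conrey, Farmer and Zirnbauer, in the weakened form of Definition \ref{RC}.

\begin{thm}\label{Main}
Assume RH and RC. There is a constant $C_*\in(0,\infty)$ such that for every $I$ and every $y\in\mathbb R$,
\[
\lim_{T\to\infty}\PP\Big(\max_{h\in I}|\zeta(\tfrac12+\ii\tau+\ii h)|\le e^yV_T\Big)=\bE\exp\big(-C_*e^{-2y}Z_I\big).
\]
As $y\to\infty$, the right side equals $1-C_*|I|\,(y+O(\log y))\,e^{-2y}$.
\end{thm}

\begin{thm}\label{Freezing}
Assume RH and RC, and let $\beta>1$. There is a constant $C_\beta\in(0,\infty)$ such that for every $I$,
\[
\mathcal P_T:=\frac{L}{V_T^{2\beta}}\int_I|\zeta(\tfrac12+\ii\tau+\ii h)|^{2\beta}dh\ \longrightarrow\ (C_\beta Z_I)^\beta\,\Sigma_\beta
\]
in distribution, where $\Sigma_\beta$ is independent of $Z_I$ and has Laplace transform $\exp(-s^{1/\beta})$. Moreover, for $0<k<1/\beta$,
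\[
\textnormal{MoM}_T(k,\beta)\sim\mathfrak c(k,\beta)\frac{(\log T)^{k(2\beta-1)}}{(\log\log T)^{3k\beta/2}},\qquad
\mathfrak c(k,\beta)=C_\beta^{k\beta}\,\frac{\Gamma(1-k\beta)}{\Gamma(1-k)}\,\bE Z_I^{k\beta}.
\]
\end{thm}

\begin{rmk}
Both theorems are conditional. Apart from the twisted second moment, which is classical, RC enters only in Proposition \ref{Local}, where it determines the behaviour of $\zeta$ at the scale of the spacing of its zeros. The constants $C_*$ and $C_\beta$ are built from this behaviour, so we expect some hypothesis on the statistics of zeros to be unavoidable. We do not evaluate these constants.
\end{rmk}

\subsection{Historical overview}

Fyodorov, Hiary and Keating \cite{FHK,FK} made parallel predictions for the zeta function and for characteristic polynomials of random unitary matrices. They reached them by computing moments of moments and postulating a freezing transition. Assiotis and Keating \cite{AK}, whose paper is our starting point, single out the justification of this picture as a major problem.

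For random matrices much is now known. The integer moments of moments were obtained in \cite{BK,AK}, and the real supercritical ones by Assiotis and Najnudel \cite{AN}. Chhaibi, Madaule and Najnudel \cite{CMN} proved tightness of the recentred maximum, Paquette and Zeitouni \cite{PZ} proved its convergence, and Lambert, Najnudel, Paquette and Zeitouni \cite{LNPZ} identified the limit.

For the zeta function, the conjecture asserts that the limit in Theorem \ref{Main} exists and has right tail $\sim Cye^{-2y}$, see \cite[Conjecture 2]{Sound}. The leading order of the maximum was found in \cite{Naj,ABBRS}, and Harper \cite{Harper} proved the upper bound to second order. The strongest result is that of Arguin, Bourgade and Radziwi\l\l{} \cite{ABR1,ABR2}: unconditionally,
\begin{equation}\label{ABR}
\max_{|h|\le1}\log|\zeta(\tfrac12+\ii\tau+\ii h)|-\log V_T\quad\text{is tight as }T\to\infty,
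\end{equation}
with right tail of order $ye^{-2y}$. Ouimet \cite{Ouimet} recently obtained a Gumbel limit on growing intervals slightly to the right of the critical line, where $\log\zeta$ is well approximated by a sum over primes. He records convergence on the line itself as open, and we know of no earlier proof under any standard conjecture. The exponent of $\log T$ in the partition function is due to Arguin, Ouimet and Radziwi\l\l{} \cite{AOR}. For $\textnormal{MoM}_T$ in other ranges see \cite{BK2,Curran}, and for the Gaussian analogue of Theorem \ref{Freezing} see \cite{MRV}.

The difficulty on the critical line is that the maximum depends on the zeros near points where the primes behave very atypically. The proportion of such points tends to zero, so limit theorems for zeros near a typical point give no information about them. Our main new step is a limit theorem for $\zeta$ near several points, conditionally on the whole trajectories of the prime sums at those points. We add a little noise to the prime sums, which makes the conditional law essentially a short Dirichlet polynomial weight, and the ratios conjecture computes all local moments under such a weight.

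Several other ingredients come from earlier work. The random walk description of the Euler product appears in \cite{ABH}. Encoding its trajectories by Dirichlet polynomials and using twisted moments is the method of \cite{Harper,ABR1}. Conrey and Snaith \cite{CS1,CS2} derived mollified moments and correlations of zeros from ratios. Barriers, entropic repulsion and truncated derivative martingales belong to the theory of branching random walks \cite{Aid,BDZ}. Counting one point per cluster by factorial moments is a classical device, also used in \cite{Ouimet}. Critical chaos for the random Euler product, in a different normalization, was constructed by Saksman and Webb \cite{SW}, see also \cite{HKK}.

\subsection{Organization of the paper}

Section 2 sets up the conditioning and proves the conditional limit theorem. In Section 3 we show that the number of clusters of high points is asymptotically mixed Poisson, and deduce both theorems. Section 4, which is unconditional and can be read independently, treats $Z_I$.

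\section{Conditioning on the primes}

RH and RC are assumed throughout Sections 2 and 3. Under $\PP$ we set $\chi_p=p^{-\ii\tau}$, so that a function of $(\chi_p)$ can be averaged by either $\E$ or $\bE$. We write
\[
\zeta_h(w)=\zeta(\tfrac12+\ii\tau+\ii h+w/L),\qquad \xi_h=\zeta_h'/\zeta_h .
\]
On RH the modulus of the completed zeta function increases with the distance from the critical line. By Stirling's formula this gives, for fixed $a>0$,
\begin{equation}\label{mono}
|\zeta_h(w)|\ll_a|\zeta_h(a+\ii\Im w)|\qquad(|\Re w|\le a,\ |\Im w|\le\sqrt T).
\end{equation}

\subsection{Preliminaries on the ratios conjecture}

For finite lists $A,A',\Gamma,\Gamma'$ of shifts, and $s=\frac12+\ii\tau$, let
\[
R=\frac{\prod_{\alpha\in A}\zeta(s+\alpha)\prod_{\alpha\in A'}\zeta(\bar s+\alpha)}{\prod_{\gamma\in\Gamma}\zeta(s+\gamma)\prod_{\gamma\in\Gamma'}\zeta(\bar s+\gamma)},
\]
and let $R_p$ be its Euler factor, a function of $\chi_p$. The product $\br R=\prod_p\bE R_p$ is defined, as usual, by extracting the factor
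\[
\frac{\mathcal Z(A,A')\mathcal Z(\Gamma,\Gamma')}{\mathcal Z(A,\Gamma')\mathcal Z(\Gamma,A')},\qquad \mathcal Z(A,A')=\prod_{\alpha\in A,\,\alpha'\in A'}\zeta(1+\alpha+\alpha').
\]
What remains converges absolutely if all shifts have real part above $-1/4$. If $G$ depends on $(\chi_p)_{p\le x}$, we put $\br{RG}=\bE[G\prod_{p\le x}R_p]\prod_{p>x}\bE R_p$. The last product is defined in the same way, using $\zeta_{>x}(s)=\zeta(s)\prod_{p\le x}(1-p^{-s})$.

A \emph{swap} $\sigma$ is a pair $U\subset A$, $U'\subset A'$ with $|U|=|U'|$. Let $R^\sigma$ be $R$ with $A,A'$ replaced by $(A\setminus U)\cup(-U')$ and $(A'\setminus U')\cup(-U)$. Let $\mathsf e_\sigma=\E\prod_{\alpha\in U\cup U'}(\tau/2\pi)^{-\alpha}$.

\begin{defn}\label{RC}
RC is the following statement. There is $\delta\in(0,\frac1{10}]$ such that, for lists of any fixed lengths and any fixed $C_0\ge1$,
\[
\E R=\sum_\sigma\mathsf e_\sigma\br{R^\sigma}+O(T^{-\delta}),
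\]
uniformly when the real parts lie in $[-C_0/L,\delta]$ for $A,A'$ and in $[1/(C_0L),C_0/L]$ for $\Gamma,\Gamma'$, and the imaginary parts lie in $[-T^\delta,T^\delta]$.
\end{defn}

The conjecture of \cite{CFZ}, with the uniformity stated in \cite[Section 2.1]{CS1}, has error $O(T^{-1/2+\eps})$ in a much larger range.

Put $\eta=\delta/10$ and extend $\chi$ completely multiplicatively. A polynomial $G=\sum_{(a,b)=1}c_{a,b}\chi(a)\overline{\chi(b)}$ has \emph{length} $\max\{ab:c_{a,b}\neq0\}$. It is \emph{short} if its length is at most $T^\eta$. If $G\ge0$ then $|c_{a,b}|\le\bE G$, so termwise integration gives
\begin{equation}\label{mean}
\E G=(1+O(T^{-1/2}))\,\bE G\qquad\text{for short }G\ge0 .
\end{equation}

\begin{prop}\label{Twist}
In Definition \ref{RC}, suppose that all shifts are bounded and have real part $O(1/L)$, and that the elements of $A\cup(-A')$ are at mutual distances $\gg1/L$. Then, for short $G\ge0$,
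\[
\E[RG]=\sum_\sigma\mathsf e_\sigma\br{R^\sigma G}+O(T^{-\eta}\bE G).
\]
\end{prop}

\begin{proof}
Let $H=T^{2\eta}$ and $a\le T^\eta$. Moving the contour to $\Re\alpha=2$ shows that
\[
\frac1{\ii\sqrt\pi H}\int_{\delta-\ii T^{3\eta}}^{\delta+\ii T^{3\eta}}\zeta(s+\alpha)a^{1/2+\alpha}e^{\alpha^2/H^2}d\alpha
\quad\text{and}\quad
\sum_{a'\ge1}\chi(a')\sqrt{\frac a{a'}}\,e^{-H^2\log^2(a/a')/4}
\]
agree with each other, and with $\chi(a)$, up to an error smaller than any power of $T$. We represent $\overline{\chi(b)}$ similarly by $\zeta(\bar s+\alpha')$. On RH we have $R\ll T^{O(1)}$ \cite[\S14.14]{Tit}. So $\E[R\chi(a)\overline{\chi(b)}]$ can be computed by applying RC with the two extra shifts $\alpha,\alpha'$.

A swap involving $\alpha$ or $\alpha'$ has $\mathsf e_\sigma\ll T^{-\delta}$. Its zeta factors are evaluated at real part at least $3/4$ and at distance $\gg1/L$ from the pole when they are in the numerator. They are therefore $T^{o(1)}$ on RH. In every other term we move both contours to real part $2$ and expand in Dirichlet series. The same computation as above then yields $\mathsf e_\sigma\br{R^\sigma\chi(a)\overline{\chi(b)}}$. The total error is $O(abT^{-\delta+o(1)})$, and we sum over $ab\le T^\eta$.
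\end{proof}

Apply this to $R=|\zeta_h(w)|^2$ with $w=2+\ii v$, $|v|\le3$. The nontrivial swap contributes a nonpositive term, because $\zeta(1-4/L)<0$. Hence, for short $G\ge0$,
\begin{equation}\label{second}
\E[|\zeta_h(w)|^2G]\ll L\,\bE[\pi G]+T^{-\eta}\bE G,\qquad \pi=\prod_{p\le T}\frac{R_p}{\bE R_p}.
\end{equation}

\subsection{Noisy prime sums and polynomial weights}

Put $n=\log L$, $N=\lfloor n\rfloor$ and $\varpi=n/N$, so that $\varpi\to1$. We use three integers $B,\ell,r$, each sufficiently large in terms of the previous ones, and $T$ always tends to infinity first. We write $o_r(1)$ for a quantity whose modulus has a $\limsup$ in $T$ that tends to $0$ as $r\to\infty$. Implied constants do not depend on $B,\ell,r$ unless indicated. Set
\[
m=N-\ell,\qquad K=\ell^5,\qquad \Delta=r^{10}e^{-r},\qquad \br j=\min(j,N-j).
\]
Split the primes into blocks $P_r=\{\log p\le e^{\varpi r}\}$ and $P_j=\{e^{\varpi(j-1)}<\log p\le e^{\varpi j}\}$, $r<j\le N$. For large $T$ the block $P_r$ is the fixed set $\{\log p\le e^r\}$. For $r<j\le m$ define
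\begin{gather*}
S_r(h)=-\sum_{p\in P_r}\log|1-\chi_pp^{-1/2-\ii h}|,\qquad
Y_j(h)=\Re\sum_{p\in P_j}\sum_{a=1}^{N-j}\frac{\chi_p^a}{a\,p^{a(1/2+\ii h)}},\\
S_j=S_r+Y_{r+1}+\dots+Y_j .
\end{gather*}
If $W=\sum_{p\in P_j}W_p(\chi_p)$ with $\bE W_p=0$, we call $(\sum_p\|W_p\|_\infty^2)^{1/2}$ the \emph{size} of $W$. By Hoeffding's inequality,
\begin{equation}\label{hoeff}
\|W\|_{L^q(\bP)}\ll\sqrt q\ \textnormal{size}(W).
\end{equation}
The sizes of $Y_j(h)$ and $Y_j'(h)$ are $O(1)$ and $O(e^{\varpi j})$.

Fix an even real entire function $f$ of exponential type at most $1$ with $\int f^2=1$ and $|f(x)|\ll\exp(-|x|^{1/2})$ on $\mathbb R$. A multiple of $\prod_{a\ge1}\operatorname{sinc}(a^{-3/2}x/3)$ will do. Put
\[
\kappa_j(x)=\br j^{10}f(\br j^{10}x)^2,\qquad \varphi(x)=(\pi\varpi)^{-1/2}e^{-x^2/\varpi},\qquad g_j=\varphi*\kappa_j .
\]
The density $\kappa_j$ has mass $O(e^{-\br j^3})$ outside $[-\br j^{-4},\br j^{-4}]$. Hence
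\begin{equation}\label{gphi}
g_j(t)=(1+O(\br j^{-2}))\varphi(t)\qquad(|t|\le2\br j).
\end{equation}

We now add independent noise. Let $\tilde\omega$ be obtained from $\omega=(\chi_p)_{p\in P_r}$ by rotating each coordinate through an angle whose density is the Fej\'er kernel of order $N$. By \eqref{mean}, $\tilde\omega$ has density $1+o(1)$ with respect to Haar measure. Let $\tilde S_r$ be $S_r$ evaluated at $\tilde\omega$. For each $j$ and each point $h$ under consideration, let $\tilde Y_j(h)$ be $Y_j(h)$ plus an independent variable with density $\kappa_j$. Put $\tilde S_j=\tilde S_r+\tilde Y_{r+1}+\dots+\tilde Y_j$.

\begin{defn}
A configuration consists of $k\le K$ points $h_i\in I$, integer intervals $J_i\subset(r,m]$, numbers $|t_{ij}|\le\br j$ for $j\in J_i$, and a value of $\tilde\omega$. We require that $e^{\varpi j}|h_i-h_{i'}|\ge K\br j^4$ whenever $i\ne i'$ and $j\in J_i\cap J_{i'}$. We let $\eps_j$ be the maximum of $e^{-\varpi j}$ and of $e^{-\varpi j}/|h_i-h_{i'}|$ over these pairs.
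\end{defn}

Let $F_r$ be the product of the Fej\'er kernels at $\tilde\omega\omega^{-1}$, and set
\[
F_j^\circ=\prod_{i:\,j\in J_i}\kappa_j(Y_j(h_i)-t_{ij}),\qquad F^\circ=F_r\prod_{j>r}F^\circ_j .
\]
For any function $\Phi\ge0$ of $\tau$, the vector $(\tilde\omega,(\tilde Y_j(h_i)))$ has density $\E[\Phi F^\circ]$ at $(\tilde\omega,(t_{ij}))$ under $\Phi\,d\PP$.

\begin{prop}\label{Weights}
There are polynomials $q_j\ge\kappa_j$, depending only on $N-j$ when $j\ge N/2$, with the following properties. Let $F_j$ and $F$ be $F_j^\circ$ and $F^\circ$ with $\kappa_j$ replaced by $q_j$.
\begin{itemize}
\item[(i)] $F$ has length at most $T^{\eta/4}$. Both $\E[F-F^\circ]$ and $\bE[F-F^\circ]$ are at most $\exp(-e^{\ell/2})\bE F$.
\item[(ii)] $\bE F^\circ_j=(1+O_k(\eps_j\br j^2))\prod_ig_j(t_{ij})$. In particular $\E F\ll_k\prod_{i,j}\varphi(t_{ij})$.
\item[(iii)] $\|F_j\|_{L^4(\bP)}\le e^{O(k\br j^2)}\bE F_j$. If $j\in J_i$ and $j\le N-r$, then $\bE[F_j(Y_j(h_i)-t_{ij})^2]\ll\br j^{-8}\bE F_j$.
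\item[(iv)] For one point $h$ with $J=(r,c]$, we have $\bE[\pi F]\asymp e^{2\tilde S_c-\varpi c}\prod_j\varphi(t_j)$, where $\tilde S_c=\tilde S_r(h)+\sum_jt_j$.
\end{itemize}
\end{prop}

\begin{proof}
By the prime number theorem, the covariance matrix of $(Y_j(h_i))_i$ under $\bP$ has entries $\frac\varpi2\mathbf 1_{i=i'}+O(\eps_j)$. The Fourier transform of $\kappa_j$ is supported in $[-2\br j^{10},2\br j^{10}]$. On that range we expand the characteristic function of each prime to second order, and use $\sum_{P_j}p^{-3/2}\ll\exp(-e^{j-1}/2)$. This shows that replacing $(Y_j(h_i))_i$ by a Gaussian vector with the same covariance changes $\bE F_j^\circ$ by at most $\exp(-e^{j/2})$. In particular
\begin{equation}\label{lower}
\bE F_j^\circ\ge e^{-O(k\br j^2)} .
\end{equation}
The Gaussian density differs from $\prod\varphi$ by $O_k(\eps_j)$ everywhere, and by a factor $1+O_k(\eps_j\br j^2)$ on $[-2\br j,2\br j]^k$. Convolving with $\kappa_j$ in each variable gives the first claim of (ii).

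Let $n_j=\lceil e^{(N-j)/2}\rceil$ and let $f_j$ be the Taylor polynomial of $f$ of degree $n_j$. Bernstein's inequality gives $|f(x)-f_j(x)|\ll|x|^{n_j+1}/(n_j+1)!$. So $\kappa_j(x)$ differs from $\br j^{10}f_j(\br j^{10}x)^2$ by at most
\[
\rho_j(x)=C\br j^{10}\Big(e^{-2n_j}+e^{2n_j}\frac{(\br j^{10}x)^{2n_j+2}}{(n_j+1)!^2}\Big).
\]
Take $q_j(x)=\br j^{10}f_j(\br j^{10}x)^2+\rho_j(x)$, so that $\kappa_j\le q_j\le\kappa_j+2\rho_j$. By \eqref{hoeff}, the $L^{4K}(\bP)$ norms of $\rho_j(Y_j-t)$ and $q_j(Y_j-t)$ are $O(\br j^{10}e^{-2n_j})$ and $O(\br j^{10})$.

The logarithm of the length of $F$ is
\[
\ll K\sum_jn_j(N-j)e^{\varpi j}+O_r(N)\ll K\ell e^{-\ell/2}L .
\]
Next, $F-F^\circ$ is at most the sum over $(i,j)$ of the short polynomials obtained from $F$ by replacing one factor $q_j$ by $2\rho_j$. By H\"older's inequality and \eqref{lower}, each has $\bP$-mean at most $e^{-3n_j/2}\bE F$. With \eqref{mean} and \eqref{gphi}, this proves (i) and the rest of (ii). The same norm bounds, \eqref{lower}, and the inequality $x^2\kappa_j(x)\le\br j^{-8}\kappa_j(x)+O(e^{-\br j^3})$ prove (iii).

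Under $\pi\,d\bP$ the $\chi_p$ are still independent. The variable $Y_j(h)$ has mean $\varpi+O(e^{-\br j})$ and variance $\frac\varpi2+O(e^{-j})$. By the argument above, block $j$ contributes $(1+O(\br j^{-2}))\varphi(t_j-\varpi)$ to $\bE[\pi F]$, and $\varphi(t-\varpi)=e^{2t-\varpi}\varphi(t)$. Block $r$ contributes $\asymp e^{2\tilde S_r(h)-r}$ by Mertens' theorem. This proves (iv).
\end{proof}

\subsection{Conditional moment bounds}

Given a configuration, let $d\nu=F\,d\PP/\E F$. In case (iv) we also put $d\nu'=|\zeta_h(w)|^2F\,d\PP/(L\bE[\pi F])$, with $w$ as in \eqref{second}. There $\bE[\pi F]=T^{o(1)}\bE F$, so $\nu'$ has mass $O(1)$.

\begin{prop}\label{Moments}
Let $q\in\mathbb N$ be fixed and let $T$ be large. The implied constants below do not depend on $q$.
\begin{itemize}
\item[(i)] If $W$ is a sum over $P_j$ as in \eqref{hoeff}, $j>r$, and $F|W|^{2q}$ is short, then $\|W\|_{2q}\ll(q+k\br j^2)^{1/2}\,\textnormal{size}(W)$ under $\nu$ and under $\nu'$.
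\item[(ii)] If $\Re w'$ lies in a fixed compact subset of $(0,\infty)$ and $|\Im w'|\le2\sqrt T$, then $\|\xi_h(w')\|_{2q}\ll_kq$ under $\nu$ and under $\nu'$.
\item[(iii)] $\|\log|\zeta_h(w)|-S_c(h)\|_{L^{20}(\nu')}\ll N-c$.
\end{itemize}
\end{prop}

\begin{proof}
By \eqref{mean} and \eqref{second}, it suffices to prove (i) under the normalized measures $F\,d\bP$ and $\pi F\,d\bP$. The blocks are then independent, and the density of block $j$ has $L^2$ norm $e^{O(1+k\br j^2)}$. We raise the exponent $2q$ to $2q+k\br j^2$, and apply the Cauchy-Schwarz inequality and \eqref{hoeff}.

For (ii) we use Selberg's estimate \cite[\S14.21]{Tit}. On RH, if $4\le x\le T$, $\Re s_1=\frac12+1/\log x$ and $\Im s_1\asymp T$, then
\[
\Big|\frac{\zeta'}\zeta(s_1)\Big|+\sum_\rho\frac{\Re s_1-\frac12}{|s_1-\rho|^2}\ll L+|D|,\qquad D=\sum_{a\le x^2}\frac{\Lambda_x(a)}{a^{s_1}},
\]
with weights $0\le\Lambda_x\le\Lambda$. Take $x=T^{\eta/(8q\max(1,\Re w'))}$, and give $s_1$ the same ordinate as the point $s$ corresponding to $w'$. Since $|s_1-\rho|\ll q|s-\rho|$, the partial fraction expansion gives $|\xi_h(w')|\ll q(1+|D|/L)$. Block $j$ of $D/L$ has size $O(e^{-\varpi(N-j)})$ and vanishes unless $e^{-\varpi(N-j)}\ll1/q$. Block $r$ is $o(1)$. By (i), $\|D/L\|_{2q}\ll_k1$, and (ii) follows.

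Now let $\upsilon\in C_c^\infty(\mathbb R)$ with $\upsilon(0)=1$, and write $\upsilon(x)=\int\hat\upsilon(v)e^{-\ii vx}dv$. On RH we may shift the contour in $\int_{|v|\le\sqrt T}\hat\upsilon(v)\log\zeta_h(w+\ii v)dv$ into the region of absolute convergence. This gives
\begin{equation}\label{conv}
\log\zeta_h(w)=\sum_{a\ge2}\frac{\Lambda(a)\chi(a)\upsilon(\frac{\log a}L)}{a^{1/2+\ii h+w/L}\log a}-\ii\int_{|v|\le\sqrt T}\hat\upsilon(v)\int_0^v\xi_h(w+\ii v')\,dv'dv+o(1).
\end{equation}
For (iii) take $\upsilon$ supported in $[-\eta/40,\eta/40]$. The integral has norm $O(1)$ by (ii). Subtract $S_c(h)$ from the real part of the sum. Block $r$ becomes $o(1)$, the blocks $r<j\le c$ have size $O(e^{-\br j})$, and the blocks $j>c$ have size $O(1)$. For $j>c$ we have $F_j=1$, so (i) holds without the term $k\br j^2$. Summing over the blocks proves (iii).
\end{proof}

\subsection{The conditional limit theorem}

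Let $\mathcal T=\prod_{s\ge\ell}[-s,s]$, with the product topology. To a vector $(t_j)_{r<j\le m}$ we attach the element $(t_{N-s})_{\ell\le s\le N/2}$ of $\mathcal T$, padded with zeros. Define
\[
\mathsf f_h(v)=|\zeta_h(\ii v)|\,e^{-S_{N-r}(h)},\qquad v\in\mathbb R .
\]

\begin{prop}\label{Local}
Fix $\ell$ and $r$. There is a weakly continuous family $(\mathsf L_t)_{t\in\mathcal T}$ of laws on $C(\mathbb R)$, not depending on $I$, with the following property. Take any configurations, depending on $T$, of $k$ points at mutual distances at least $\Delta$, with all $J_i=(r,m]$. Suppose that $(t_{ij})_j\to t^{(i)}$ in $\mathcal T$. Then the law of $(\mathsf f_{h_1},\dots,\mathsf f_{h_k})$ under $\nu$ converges to $\mathsf L_{t^{(1)}}\otimes\dots\otimes\mathsf L_{t^{(k)}}$.
\end{prop}

\begin{proof}
\emph{Step 1: ratios.} Let $R$ be a product of finitely many factors $\zeta_{h_i}(a)/\zeta_{h_i}(w)$ and conjugates of such factors. Each $w$ is fixed with $\Re w>0$. The variables $a$ lie on circles about $0$ with distinct radii exceeding every $|w|$. We claim that $\nu(R)$ is bounded and converges to a product over $i$, whose $i$-th factor depends only on $t^{(i)}$ and on the variables attached to $h_i$.

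Let $R^\sigma_j=\prod_{p\in P_j}R^\sigma_p$ and $x=\exp(e^{\varpi m})$. By Proposition \ref{Twist},
\[
\nu(R)=(1+o(1))\sum_\sigma\mathsf e_\sigma\prod_{p>x}\bE R_p^\sigma\prod_{j=r}^m\theta^\sigma_j+o(1),\qquad\theta^\sigma_j=\frac{\bE[F_jR^\sigma_j]}{\bE F_j}.
\]
The prime number theorem gives, for $a\ne0$ and with $\gamma_0$ denoting Euler's constant,
\[
\zeta_{>x}(1+a/L)\to\frac{e^{\ell-\gamma_0}}a\exp\int_0^{e^{-\ell}}\frac{1-e^{-au}}u\,du .
\]
It also gives $\zeta_{>x}(1+\ii d+O(1/L))\to1$ for $\Delta\le|d|\le|I|$. So the product over $p>x$ has a finite limit, which factorizes over the points.

A swapped shift remains attached to the same point $h_i$. Let $e_i$ be the number of elements of $U'$ attached to $h_i$, minus the number of elements of $U$ attached to $h_i$. Then
\[
R_j^\sigma=\Theta_je^{W_j},\qquad\Theta_j=\exp\Big(-2\ii\sum_ie_i\sum_{p\in P_j}\Im\log(1-\chi_pp^{-1/2-\ii h_i})\Big),
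\]
where $W_j$ has size $O(e^{j-N})$. Here constants may depend on $k$ and on the shifts. Since $|\Theta_j|=1$, the proof of Proposition \ref{Moments}(i) gives
\begin{equation}\label{theta}
\theta_j^\sigma=\frac{\bE[F_j\Theta_j]}{\bE F_j}+O\big((N-j)e^{j-N}\big)\qquad(j>r).
\end{equation}
For $j=r$ the same holds with error $o(1)$.

Now fix $s=N-j$. By the central limit theorem, the variables $Y_j(h_i)$ and the contributions of each $h_i$ to $\log\Theta_j$ and $W_j$ are jointly asymptotically Gaussian. The limits attached to different points are independent, and their covariances do not depend on the points. Uniform integrability follows from \eqref{hoeff}. Hence $\theta^\sigma_{N-s}$ converges to a product over $i$ of the required kind. The limiting real and imaginary parts of the prime sum at $h_i$ are independent with variance $\frac12$. So the first term in \eqref{theta} tends to $\exp(-\sum e_i^2)$.

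If some $e_i\ne0$, then $\lim|\theta^\sigma_{N-s}|\le\frac12$ for all large $s$. As the errors in \eqref{theta} are summable, $\prod_j\theta_j^\sigma\to0$. If all $e_i=0$, then $\Theta_j=1$, and the product converges by dominated convergence. Such a swap is a collection of swaps, one at each point. Moreover $\mathsf e_\sigma$ tends to the product of the numbers $e^{-a}$, or $e^{-\bar a}$, over the swapped factors. The claim follows.

\emph{Step 2: the shape.} By Cauchy's formula in the variables $a$, all joint moments of the $\xi_{h_i}(w)$ and their conjugates converge, and the limits factorize over $i$. By Proposition \ref{Moments}(ii) they determine a law. So the finite-dimensional distributions of $(\xi_{h_i})_i$ on $\Re w>0$ converge to a product law.

The functions $\zeta_{h_i}/\zeta_{h_i}(2)$ are bounded in probability on every disc, by \eqref{mono} and Proposition \ref{Moments}(ii). By Montel's theorem they are tight. Any limit is entire, equals $1$ at $w=2$, and has no zeros in $\Re w>0$. It is therefore determined by its logarithmic derivative there. Thus these functions converge jointly in law to independent limits.

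\emph{Step 3: the height.} It remains to treat $\log|\zeta_h(2)|-S_{N-r}(h)$. Use \eqref{conv} with $w=2$. Choose $\upsilon$ so that $e^{-2x}\upsilon(x)$ equals $1$ on $[0,(1-\eps)e^{-r}]$ and decreases to $0$ at $(1+\eps)e^{-r}$. By Proposition \ref{Moments}(i), the real part of the sum differs from $S_{N-r}(h)$ by $O_r(\sqrt\eps)+o(1)$ in $L^2(\nu)$. Indeed, the unmatched primes lie in two blocks and have size $O(\sqrt\eps)$. The unmatched higher powers in block $j$ have size $O(e^{-j})$, and $o(1)$ for fixed $j$.

By Proposition \ref{Moments}(ii), the integral in \eqref{conv} can be truncated to a bounded range with arbitrarily small error in $L^2(\nu)$. The height is thus approximated in probability, uniformly for large $T$, by functionals of the shape that are continuous at its limit. This proves the convergence. Continuity in $t$ follows by a diagonal argument, because the approximating vectors were arbitrary.
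\end{proof}

\section{High point count asymptotics}

Fix $y\in\mathbb R$, and put $V=e^yV_T$ and $\mathcal H=I\cap L^{-1}\mathbb Z$.

\begin{defn}
An activation rule is a continuous map $\mathfrak a$ from nonnegative continuous functions on $[0,1]$ to $[0,1]$ with two properties. First, $\mathfrak a(\mathsf f)=0$ when $\max\mathsf f\le e^{-u_0}$, for some $u_0$. Second, $|\mathfrak a(e^s\mathsf f)-\mathfrak a(\mathsf f)|\ll|s|$.
\end{defn}

Given $\tau$, declare each $h\in L^{-1}\mathbb Z$ \emph{active} with probability $\mathfrak a(|\zeta_h(\ii\,\cdot)|/V)$, independently of the other points and of the noise. Both main theorems follow from the next one.

\begin{thm}\label{Void}
For every activation rule there is $C(\mathfrak a)\in[0,\infty]$ such that, for all $I$ and $y$,
\[
\PP(\text{no point of $\mathcal H$ is active})\to\bE\exp\big(-C(\mathfrak a)e^{-2y}Z_I\big).
\]
\end{thm}

Put $\lambda=(\log V)/n$ and
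\[
X_j(h)=\lambda\varpi j-S_j(h),\qquad\tilde X_j(h)=\lambda\varpi j-\tilde S_j(h),\qquad x=x(h)=r-\tilde S_r(h).
\]
Thus $\tilde X_r=x+o(1)$. Let $\Omega$ be the set of $\tilde\omega$ for which $x\ge-3\log r$ and $|x'|\le re^r$ on $I$, and
\[
\int_Ie^{r-2x}dh\le r^{-1/3},\qquad\int_I|x|e^{r-2x}dh\le B .
\]
By Proposition \ref{Euler} and Mertens' theorem, under Haar measure,
\begin{equation}\label{small}
\lim_{B\to\infty}\liminf_{r\to\infty}\bP(\Omega)=1,\qquad\int_Ixe^{r-2x}dh\to e^{\gamma_0}Z_I\quad\text{in probability}.
\end{equation}

\subsection{Preliminaries on Gaussian walks}

A path $(X_j)_{b\le j\le c}$, with $r\le b\le c\le m$, has increments $t_j=\lambda\varpi-(X_j-X_{j-1})$. It is \emph{tame} if $X_j\ge-10\log\br j$ and $|t_j|\le\br j$ throughout. The \emph{mass} of a set of paths with given start is the integral over it of
\begin{equation}\label{tilt}
\prod_j\varphi(t_j)=e^{2\lambda(X_c-X_b)-\lambda^2\varpi(c-b)}\prod_j\varphi(X_j-X_{j-1}).
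\end{equation}
Since $\lambda=1-\frac{3\log n}{4n}+\frac yn$, and $n^{s/N}\ll s+1$ for $0\le s\le N$,
\begin{equation}\label{lambda}
e^{-\lambda^2n}\sim e^{-2y}L^{-1}n^{3/2},\qquad e^{-\lambda^2\varpi s}\ll e^{-\varpi s}(s+1)^{3/2}.
\end{equation}

Let $\mathsf P_x$ be the law of the walk with step density $\varphi$ started from $x$. We use the following standard facts, for $x,z\ge0$ and a walk of $s$ steps, see \cite[Section 2]{Aid} and \cite[Proposition 18]{Doney}:
\begin{gather}
\mathsf P_x(\min X\ge0)\ll\frac{1+x}{(s+1)^{1/2}},\qquad
\mathsf P_x(\min X\ge0,\,X_s\in[z,z+1])\ll\frac{(1+x)(1+z)}{(s+1)^{3/2}},\label{flat}\\
s^{3/2}\,\mathsf P_x(\min X\ge0,\,X_s\in dz)\to\mathsf U(x)\mathsf U(z)\,dz.\label{llt}
\end{gather}
The convergence holds on bounded intervals, locally uniformly in $x$. The function $\mathsf U$ is a multiple of a renewal function, and $\mathsf U(x)/x$ has a positive limit at infinity. The dependence on $\varpi\to1$ is removed by scaling.

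Start the walk from $0$, decompose it at the time $i$ of its minimum, and reverse time before $i$. By \eqref{flat}, the probability that $X_i\ge-a-10\log(1+i)$ for all $i\le s$ is
\[
\ll\sum_{i\le s}\min\Big\{\frac1{(i+1)^{1/2}},\frac{(1+a+\log(1+i))^2}{(i+1)^{3/2}}\Big\}\frac1{(s-i+1)^{1/2}}\ll\frac{1+a}{(s+1)^{1/2}} .
\]
Apply this to the first third and to the reversed last third of a path on $[b,c]$, and bound the density of the middle third. We obtain
\begin{equation}\label{ballot}
\mathsf P_x\big(X_j\ge-10\log\br j\ \forall j,\ X_c\in[z,z+1]\big)\ll\frac{(x+11\log\br b)(z+11\log\br c)}{(c-b+1)^{3/2}}
\end{equation}
whenever the event is nonempty. Consequently, the tame paths on $[b,m]$ that start at $x$ and end below $\ell^2+1$ have mass
\begin{equation}\label{mass}
\ll e^{3\ell^2}e^{-\varpi(N-b)}(x+11\log\br b)\,e^{-2\lambda x}.
\end{equation}

Put $r'=\lfloor\frac12\log r\rfloor$.

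\begin{prop}\label{Repulsion}
Let $x\ge\frac12r^{1/4}$. Consider the event that $X_j\ge-10\log\br j$ on $[r,m]$, that $X_m\le\ell^2$, and that some $j\in(r,N-r']$ has $X_j<\br j^{1/100}$ or $|t_j|>\br j$. Its $\mathsf P_x$-probability is $o_r(1)\,xN^{-3/2}$, uniformly in $x$.
\end{prop}

\begin{proof}
Apply \eqref{ballot} before and after $j$. The event $X_j<\br j^{1/100}$ contributes
\[
\ll x\,\ell^4\br j^{3/100}(j-r)^{-3/2}(m-j)^{-3/2}.
\]
The sum over $j>r+r^{2/5}$ is $o_r(1)xN^{-3/2}$. For smaller $j$ the walk must drop by $x/2$ within $r^{2/5}$ steps, which has probability at most $\exp(-r^{1/20})$. Using this bound before $j$, these terms are also negligible.

Next, suppose that step $j$ equals $t$. Delete it and raise the resulting path by $|t|+1$. By \eqref{ballot}, the conditional probability is $\ll x\ell^4(1+|t|)^3N^{-3/2}$. It remains to integrate against $\varphi(t)$ over $|t|>\br j-2$ and to sum over $j$.
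\end{proof}

\begin{defn}
A point $h\in\mathcal H$ is admissible if $\tilde X(h)$ is tame on $[r,m]$ and $\tilde X_m(h)\le\ell^2$. It is good if, in addition, $x(h)\ge r^{1/4}$ and $\tilde X_j(h)\ge\br j^{1/100}$ for $r\le j\le N-r'$.
\end{defn}

For $\tilde\omega\in\Omega$, Proposition \ref{Weights}(ii) gives
\begin{equation}\label{notgood}
\sum_{h\in\mathcal H}\PP(h\text{ is admissible but not good}\mid\tilde\omega)=o_r(1).
\end{equation}
Indeed, the points with $x<r^{1/4}$ contribute $O_\ell(r^{1/4-1/3})$ by \eqref{mass}. For the others we use \eqref{tilt}, \eqref{lambda} and Proposition \ref{Repulsion}.

\subsection{First moment estimates}

Let $\zeta_h^*=\max_{0\le v\le1}|\zeta_h(\ii v)|$. Let $c(h)$ be the largest $c\le m$ such that $|Y_j(h)|\le\br j/2$ for $r<j\le c$. Let $\mathcal G$ be the event that $\tilde\omega\in\Omega$, that $\|S_r-\tilde S_r\|_{C^1(I)}\le1$, and that for every $h\in I$,
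\[
c(h)\ge\lfloor N/2\rfloor,\qquad X_j(h)\ge-5\log\br j\quad(r\le j\le c(h)).
\]

\begin{prop}\label{First}
The following bounds hold, the second uniformly in $u\in\mathbb R$ and the last two for fixed $u$:
\begin{align}
\PP(\tilde\omega\in\Omega,\ \mathcal G^c)&\ll B\ell^{-7}+o_r(1),\label{f1}\\
\sum_{h\in\mathcal H}\PP(\mathcal G,\ \zeta^*_h>Ve^{-u})&\ll Be^{2u}(\ell+|u|)^2,\label{f2}\\
\sum_{h\in\mathcal H}\PP\big(\mathcal G,\ \zeta_h^*>Ve^{-u},\ \{c(h)<m\text{ or }X_m(h)>\ell^2-2\}\big)&\ll B\ell^{-6},\label{f3}\\
\sum_{h\in\mathcal H}\PP(h\text{ is admissible},\ \zeta_h^*>Ve^{-u}\mid\tilde\omega)&\ll B\ell^4\quad(\tilde\omega\in\Omega).\label{f4}
\end{align}
\end{prop}

\begin{proof}
The condition on $S_r-\tilde S_r$ holds with probability $1-o(1)$. Call the noise at $h$ \emph{small} if $|\tilde Y_j(h)-Y_j(h)|\le\br j^{-4}$ for all $j$. This has probability $1-O(e^{-\ell})$, independently of $\tau$ and $\tilde\omega$. So in each one-point bound for $X$ we may assume, at the cost of a factor $2$, that the noise is small, and hence that $|\tilde X_j-X_j|\le2$.

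\emph{The barrier.} We use the inequality
\begin{equation}\label{sobolev}
\max_Ig\le|I|^{-1}\int_Ig+\int_I|g'| .
\end{equation}
With $g=Y_j^{2j}$, together with \eqref{mean} and \eqref{hoeff}, it gives $\PP(\max_I|Y_j|>j/2)\le(C/j)^j$ for $r<j\le N/2$. The sum over $j$ is $o_r(1)$.

Suppose that some $h$ first crosses the barrier at $j\le c(h)$. Then
\[
X_i\ge-5\log\br i\ \ (i<j),\qquad|Y_i|\le\br i/2\ \ (i\le j),\qquad X_j\le-5\log\br j .
\]
Replace the indicator of each inequality by a $1$-Lipschitz cutoff that vanishes when the inequality fails by $1$. Let $g(h)$ be the product of these cutoffs. Then $|g'|\ll\mathbf 1_{g>0}\sum_{r\le i\le j}(j-i+1)|Y_i'|$ almost everywhere, where $Y_r=S_r$. By Proposition \ref{Moments}(i) and the definition of $\Omega$, the sum contributes a factor $O(\br je^{\varpi j})$ under $\nu$.

If $g(h)>0$ and the noise is small, then $\tilde X(h)$ is tame up to $j-1$, $|t_j|\le\br j$, and $\tilde X_j\le3-5\log\br j$. Apply \eqref{ballot} up to $j-1$ and a Gaussian tail bound to the last step. By \eqref{tilt} and \eqref{lambda}, these paths have mass
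\[
\ll e^{-\varpi j}(x+11\log r)e^{r-2x}\br j^{-9}.
\]
By \eqref{sobolev}, a crossing at $j$ has probability $O(B\br j^{-8})$. Summing over $j$ proves \eqref{f1}.

\emph{High points.} Subharmonicity and \eqref{mono} give $(\zeta_h^*)^2\ll\int_{-3}^3|\zeta_h(2+\ii v)|^2dv$. Hence, for a small absolute constant $c_0$,
\[
\mathbf 1\{\zeta^*_h>Ve^{-u}\}\ll\frac{e^{2u}}{V^2}\int_{-3}^3|\zeta_h(2+\ii v)|^2\,\mathbf 1_{E_v}\,dv,\qquad E_v=\{|\zeta_h(2+\ii v)|>c_0Ve^{-u}\}.
\]
Let $c\ge\lfloor N/2\rfloor$, and let $E$ be an event determined by $\tau$ and the noisy path up to $c$. Combine Proposition \ref{Weights}(iv), \eqref{tilt} and \eqref{ballot}. The exponents in $c$ add up to $-(1-\lambda)^2\varpi c\le0$, those in $z$ to $2(\lambda-1)z\le O(1)$, and $V^{-2}LN^{-3/2}\ll L^{-1}$. Therefore
\begin{multline}\label{high}
\PP\big(\zeta_h^*>Ve^{-u},\ E,\ \tilde X(h)\text{ tame up to }c,\ \tilde X_c\in[z,z+1]\ \big|\ \tilde\omega\big)\\
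\ll L^{-1}e^{2u}(x+11\log r)e^{r-2x}(z+11\log\br c)\,\sup\nu'(E\cap E_v),
\end{multline}
where the supremum is over $v$ and over these paths. Taking $c=m$, bounding $\nu'$ by $O(1)$ and summing over $z\le\ell^2$ gives \eqref{f4}.

To treat the case $c(h)=c$, let $E$ require that $|S_c-\tilde S_c|\le2$ and, if $c<m$, that $|Y_{c+1}|>\br{c+1}/2$. On $E\cap E_v$ we have $\log|\zeta_h(2+\ii v)|-S_c\ge z-u-O(1)$. Proposition \ref{Moments}(i) and (iii) and the Cauchy-Schwarz inequality give
\[
\nu'(E\cap E_v)\ll\min\Big\{1,\Big(\frac{\br c+|u|}{\max(z,1)}\Big)^{10}\Big\}\times\begin{cases}\br c^{-10},&c<m,\\1,&c=m.\end{cases}
\]
Summing \eqref{high} over $z$, $c$ and $h$ proves \eqref{f2} and \eqref{f3}.
\end{proof}

\subsection{Factorial moments}

Call a point a \emph{leader} if it is active and the $r$ points of $L^{-1}\mathbb Z$ preceding it are not. Let $\mathcal N$ be the number of good leaders in $\mathcal H$.

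\begin{prop}\label{Factorial}
There are constants $0\le c_{\ell,r}\ll_\ell1$, not depending on $B$, $I$ or $y$, with the following property. Put $\Xi=c_{\ell,r}e^{-2y}\int_Ixe^{r-2x}dh$. Uniformly for $\tilde\omega\in\Omega$ and $k\le K$,
\[
\E[\mathcal N(\mathcal N-1)\cdots(\mathcal N-k+1)\mid\tilde\omega]=\Xi^k+O(\exp(-e^{\ell/3}))+o_r(1).
\]
\end{prop}

\begin{proof}
We count $k$-tuples of distinct good leaders. Their mutual distances exceed $r/L$.

\emph{Tuples containing a pair closer than $\Delta$.} Reorder the tuple so that it begins with a maximal $\Delta$-separated subset, and give those points $J_i=(r,m]$. A later point $h_i$ is at a distance $d\in(r/L,\Delta)$ from the nearest earlier one. Let $b\ge r$ be minimal such that $e^{\varpi j}d\ge K\br j^4$ for $b<j\le m$, and put $J_i=(b,m]$. This defines a configuration. So the noisy increments indexed by the $J_i$ have joint density $\ll_\ell\prod\varphi(t_{ij})$.

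We have $b\le N-r'$, because $d>r/L$. Given the earlier points, $O_\ell(\br b^{10}e^{\varpi(N-b)})$ positions of $h_i$ lead to a given $b$. If $h_i$ is good, then for some integer $x'\ge\br b^{1/100}$ its increments after $b$ define a tame path from $x'$ ending below $\ell^2+1$. By \eqref{mass}, summing over this point contributes
\[
\ll_\ell\sum_{r\le b\le N-r'}\br b^{10}\exp(-\br b^{1/100})=o_r(1).
\]
We sum over the points in reverse order. Each of the separated points contributes $O_\ell(B)$, so these tuples contribute $o_r(1)$ in total.

\emph{Separated tuples.} Given $\tau$, the events that the $h_i$ are leaders are independent. Their probabilities are
\[
\Phi\big(e^{-X_{N-r}(h_i)-\lambda\varpi r}\,\mathsf f_{h_i}\big),\qquad\text{where }\Phi(\mathsf f)=\mathfrak a(\mathsf f)\prod_{s=1}^r\big(1-\mathfrak a(\mathsf f(\cdot-s))\big).
\]
We must integrate their product against $F^\circ d\PP$, and then over good paths. By Proposition \ref{Weights}(i) and \eqref{mass}, we may replace $F^\circ d\PP$ by $(\bE F^\circ)\,d\nu$. The total error is at most
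\[
\exp(-e^{\ell/2})(CBe^{3\ell^2})^k+o_r(1)\le\exp(-e^{\ell/3})+o_r(1).
\]
Here we used that $\sum_j\eps_j\br j^2\ll r^{-8}$, so that $\bE F^\circ=(1+o_r(1))\prod g_j(t_{ij})$.

By Proposition \ref{Weights}(iii) and \eqref{mean}, $X_{N-r}-\tilde X_{N-r}$ is $O(r^{-3})+o(1)$ in $L^2(\nu)$. Since $|\Phi(e^s\mathsf f)-\Phi(\mathsf f)|\ll r|s|$, we may replace $X_{N-r}$ by $\tilde X_{N-r}$. On good paths the latter is bounded in terms of $r$. Proposition \ref{Local} and the compactness of $\mathcal T$ now show that the $\nu$-integral is, uniformly,
\[
\prod_i\Psi\big((t_{ij})_j,\tilde X_{N-r}(h_i)\big)+o_r(1),\qquad\Psi(t,z)=\int\Phi(e^{-z-r}\mathsf f)\,\mathsf L_t(d\mathsf f).
\]
The contribution of the tuple therefore factorizes. By \eqref{tilt}, the factor belonging to $h$ is
\[
e^{-\lambda^2\varpi(m-r)-2\lambda\tilde X_r}\ \mathsf E_{\tilde X_r}\Big[e^{2\lambda X_m}\,\Psi(t,X_{N-r})\prod_j\frac{g_j(t_j)}{\varphi(t_j)};\ \text{good}\Big].
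\]

Let $x\ge r^{1/4}$. We make two changes, each of which alters the expectation by $o_r(1)xN^{-3/2}$. By \eqref{gphi}, we drop the factors $g_j/\varphi$ with $j\le N-r'$. By Proposition \ref{Repulsion}, we replace all constraints at times $j\le N-r'$ by $X_j\ge0$. Here $\Psi$ is extended by projecting its argument onto $\mathcal T$.

For bounded $z$, the function $\Psi$ is a uniform limit of continuous functions of $z$ and finitely many final increments. Condition at the beginning of these increments and apply \eqref{llt}, with \eqref{flat} providing domination. It follows that $N^{3/2}$ times the expectation converges to $\mathsf U(x)$ times a constant. This constant is $O_\ell(1)$ and does not involve $x$, $y$ or $I$. By \eqref{lambda} and the asymptotic linearity of $\mathsf U$, the factor belonging to $h$ equals
\[
L^{-1}\mu(h)\big(c_{\ell,r}e^{-2y}+o_r(1)\big),\qquad\mu(h)=xe^{r-2x}\,\mathbf 1\{x\ge r^{1/4}\}.
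\]
Since $\Delta\max\mu=o_r(1)$, the separation condition can be dropped when summing these products. Finally, on $\Omega$ we have $L^{-1}\sum_h\mu(h)=\int_Ixe^{r-2x}dh+o_r(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Void}]
By \eqref{second} we have $\E(\zeta_h^*)^2\ll L$, so any one point is active with probability $o(1)$. Up to an event of probability $o(1)$, the leftmost active point of $\mathcal H$, if there is one, is therefore a leader. The noise at this point is small with probability $1-O(e^{-\ell})$. By \eqref{f1}, \eqref{f3} and \eqref{notgood},
\[
\PP(\tilde\omega\in\Omega,\ \mathcal N=0,\ \text{some point of $\mathcal H$ is active})\ll B\ell^{-6}+o_r(1).
\]

By \eqref{f4} and the case $k=1$ of Proposition \ref{Factorial}, $\Xi\le K/10$ on $\Omega$. Also $\Xi\ge-o_r(1)$ there. The Bonferroni inequalities of order $K$ give
\[
\PP(\mathcal N=0\mid\tilde\omega)=e^{-\Xi}+O(e^{-\ell})+o_r(1).
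\]
Let $c_\ell$ be a limit point of $e^{\gamma_0}c_{\ell,r}$ as $r\to\infty$. By \eqref{small},
\[
\limsup_{T\to\infty}\big|\PP(\text{no point of $\mathcal H$ is active})-\bE\exp(-c_\ell e^{-2y}Z_I)\big|\ll B\ell^{-6}+\limsup_{r\to\infty}\bP(\Omega^c).
\]
The left side does not depend on $B$, so it tends to $0$ as $\ell\to\infty$. Take for $C(\mathfrak a)$ any limit point of $(c_\ell)$ in $[0,\infty]$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $G_T(y)$ be the probability in the theorem. Use the rule $\mathfrak a_\eps(\mathsf f)=\min(1,\eps^{-1}\log^+\max\mathsf f)$. The grid cells at the ends of $I$ are negligible, since $\E(\zeta^*_h)^2\ll L$. Theorem \ref{Void} gives
\[
\limsup_TG_T(y)\le\bE\exp\big(-C(\mathfrak a_\eps)e^{-2y}Z_I\big)\le\liminf_TG_T(y+\eps)
\]
for all $y$. Let $C_*\in[0,\infty]$ be a limit point of $C(\mathfrak a_\eps)$ as $\eps\to0$. The stated convergence follows. Tightness \eqref{ABR} excludes $C_*=0$ and $C_*=\infty$. The tail follows from Proposition \ref{Euler}(iii).
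\end{proof}

\begin{proof}[Proof of Theorem \ref{Freezing}]
\emph{The limit law.} Use $\mathfrak a_\eps(\mathsf f)=1-\exp(-\int_0^1(\mathsf f^{2\beta}-\eps)_+)$. Given $\tau$, the probability that no point is active is $\exp(-e^{-2\beta y}\mathcal P_T+\mathcal E)$. Apart from the negligible end cells,
\[
0\le\mathcal E\le\sum_{h\in\mathcal H}\min\{\eps,(\zeta^*_h/V)^{2\beta}\}.
\]
By \eqref{f2} and $\beta>1$, the mean of this sum on $\mathcal G$ tends to $0$ with $\eps$, uniformly for large $T$. The probability of $\mathcal G$ can be made arbitrarily close to $1$. Hence, for some $C_\beta\in[0,\infty]$ and all $s>0$,
\[
\E e^{-s\mathcal P_T}\to\bE\exp(-C_\beta s^{1/\beta}Z_I).
\]

The same sum with $\eps=1$, together with Theorem \ref{Main}, shows that $\mathcal P_T$ is tight. So $C_\beta<\infty$. Next, for $T/2\le t\le3T$ we have $\zeta(\frac12+\ii t)=\sum_{a\le3T}a^{-1/2-\ii t}+o(1)$ \cite[\S4.11]{Tit}. If $\upsilon=1$ on $[0,2]$, it follows that
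\[
\zeta_h(0)=\int_{|v|\le\sqrt T}\hat\upsilon(v)\zeta_h(\ii v)\,dv+o(1).
\]
The part $|v|>L$ tends to $0$ in probability, uniformly for $|h|\le1$, by the decay of $\hat\upsilon$ and the second moment bound. For $I=[-2,2]$, H\"older's inequality bounds the rest by $O(V_T\mathcal P_T^{1/2\beta})$. So \eqref{ABR} gives $C_\beta>0$.

\emph{The moments.} Since $\bE\Sigma_\beta^k=\Gamma(1-k\beta)/\Gamma(1-k)$, it remains to prove uniform integrability. Take $y=0$. It suffices to show, for every $I$ and $\eps>0$, and uniformly for large $A$ and $T$, that
\begin{equation}\label{UI}
\PP\Big(\sum_{h\in\mathcal H}(\zeta^*_h/V)^{2\beta}>e^{2\beta A}\Big)\ll e^{-(2-2\eps)A}.
\end{equation}
For $A>\log^2n$ this follows from Markov's inequality and $\E\sum_h(\zeta_h^*/V)^2\ll n^{3/2}$.

For $A\le\log^2n$, fix $\ell$ and take $r=\lceil\eps A\rceil$. We run the proof of Proposition \ref{First} without conditioning on block $r$. That is, we put $F_r=1$ and replace $S_r$ and $\tilde S_r$ by the constant $\lambda\varpi r-A$, so that every path starts from $A$. The conditions on $\tilde\omega$ are dropped from $\mathcal G$. The estimates for the blocks $j>r$ are uniform in $r$, and block $r$ enters in only two places.
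\begin{itemize}
\item It contributes $1$ to $\bE[\pi F]$, so the factor $e^{r-2x}$ disappears from \eqref{high}.
\item Its density under $\pi\,d\bP$ has $L^2$ norm $e^{O(r)}$. So Proposition \ref{Moments}(i) holds for it with the factor $(q+r)^{1/2}$, part (ii) is unchanged, and (iii) holds with the bound $O(N-c+A)$.
\end{itemize}
We obtain
\begin{gather*}
\PP(\mathcal G^c)\ll Ae^{r-2A}+\sum_{j>r}(C/j)^j,\\
\sum_{h\in\mathcal H}\PP(\mathcal G,\ \zeta_h^*>Ve^{-u})\ll Ae^{2u}(A+|u|)^2 .
\end{gather*}
On $\mathcal G$, some $\zeta_h^*$ therefore exceeds $Ve^A$ with probability $O(A^3e^{-2A})$. The remaining terms of the sum in \eqref{UI} have mean $O(A^3e^{(2\beta-2)A})$ on $\mathcal G$. Markov's inequality completes the proof.
\end{proof}

\section{On the random shift $Z_I$}

In this section $x$ is a cutoff for the primes. Put $W_x=\int_IM_x\,dh$, $D_x=\int_Id_xM_x\,dh$ and $l_x=2\log(2+\psi_x)$. Recall that $\psi_x=\log\log x+\gamma_0+o(1)$.

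\begin{prop}\label{Euler}
The following hold under $\bP$.
\begin{itemize}
\item[(i)] Almost surely $d_x(h)+l_x$ is bounded below, uniformly in $x$ and $h\in I$. With probability tending to $1$, $\max_I|d_x'|\le\log x\log\log x$.
\item[(ii)] $\psi_x^{2/5}W_x\to0$ in probability, and $D_x$ converges almost surely to a limit $Z_I\in(0,\infty)$.
\item[(iii)] As $s\downarrow0$, $1-\bE e^{-sZ_I}=\frac12|I|\,s\log(1/s)+O(s\log\log(1/s))$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\mathbf Q_h$ have density $M_x(h)$ on the primes up to $x$. Each factor of $M_x(h)$ is a Poisson kernel. Under $\mathbf Q_h$ the increments of $d_x(h)$ are therefore independent, centred and bounded by $2$, and their variances are $\asymp1/p$.

By \eqref{sobolev}, $\bE\max_IM_x\ll\log x$. Let $A\ge2$, and let $G_A$ be the event that $A+d_x(h)\ge-l_x$ for all $x$ and all $h\in I$. A violation with $j\le\psi_x<j+1$ forces $M_x(h)>e^{j+2A}(2+j)^4$. Doob's inequality for the submartingale $\max_IM_x$, summed over $j$, gives $\bP(G_A^c)\ll e^{-2A}$. The bound on $d_x'$ follows from Hoeffding's inequality and \eqref{sobolev}, applied to $(d'_x)^{2q}$ with $q=\lfloor\psi_x\rfloor$. This proves (i).

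\emph{Convergence and the upper bound.} Let $\vartheta=\vartheta(h)$ be the first $x$ with $A+d_x(h)<-l_x$. Optional stopping at the exit of $d_x$ from $[-A-2\log(2+t),\sqrt t]$ gives
\begin{equation}\label{exit}
\mathbf Q_h(\psi_\vartheta>t)\ll\frac{A+\log(2+t)}{\sqrt t},\qquad\text{and hence}\qquad\mathbf Q_h[l_\vartheta]\ll\log A .
\end{equation}
Thus $\bE[W_x;G_A]\ll(A+l_x)\psi_x^{-1/2}$. This proves the claim about $W_x$. As a nonnegative martingale, $W_x$ also tends to $0$ almost surely.

The martingale $\int_I(A+d_{x\wedge\vartheta})M_{x\wedge\vartheta}\,dh$ has mean $A|I|$. Its negative part has mean $O(\log A)$, by \eqref{exit} and because $A+d_{x\wedge\vartheta}\ge-l_\vartheta-2$. It therefore converges. On $G_A$ it equals $AW_x+D_x$. So $Z_I$ exists, is nonnegative by (i), and satisfies $\bE[Z_I;G_A]\le A|I|+O(\log A)$ by Fatou's lemma. The choice $e^{2A}=1/s$ gives the upper bound in (iii).

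\emph{The lower bound.} Let $\vartheta'\le\vartheta$ be the first $x$ with $A+d_x(h)<l_x$, and put
\[
D^A_x=\int_I(A+d_x)M_x\,\mathbf 1\{\vartheta'>x\}\,dh .
\]
By (i) and the bound on $W_x$, the positive part of $D_x^A-D_x$ tends to $0$ in probability. Optional stopping and \eqref{exit} give $\bE D_x^A\ge A|I|-O(\log A)$. We claim that
\begin{equation}\label{L2}
\bE(D^A_x)^2\ll Ae^{2A}.
\end{equation}

Take $h\ne h'$, and put $x_0=\min(x,e^{1/|h-h'|})$, $a=A+d_{x_0}(h)$ and $a'=A+d_{x_0}(h')$. The numbers $c_p=\cos((h-h')\log p)/p$ have bounded partial sums over $(x_0,x]$. The product of the two Poisson kernels at $p$ has mean $1+2c_p+O(p^{-2})$. Under the corresponding tilt, the increments of $d(h)$ and $d(h')$ have means $-c_p+O(p^{-3/2})$ and covariance $c_p/2+O(p^{-3/2})$.

After $x_0$, both processes are thus martingales up to bounded deterministic corrections. Add a constant so that these martingales dominate $A+d(h)$ and $A+d(h')$ and are nonnegative up to and including the time $\vartheta'(h)\wedge\vartheta'(h')$. Optional stopping for their product shows that the primes in $(x_0,x]$ contribute $O((1+a)(1+a'))$.

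If $\vartheta'(h')>x_0$, then
\[
(1+a')M_{x_0}(h')=(1+a')e^{\psi_{x_0}+2A-2a'}\ll e^{2A}e^{\psi_{x_0}}(2+\psi_{x_0})^{-2}.
\]
Also $\bE[(1+a)M_{x_0}(h);\vartheta'(h)>x_0]\ll A$. The integrand of $\bE(D_x^A)^2$ is therefore
\[
\ll\frac{Ae^{2A}}{|h-h'|\log^2(2+1/|h-h'|)},
\]
and \eqref{L2} follows. Hence
\[
1-\bE e^{-sZ_I}\ge s\big(A|I|-O(\log A)\big)-O(s^2Ae^{2A}).
\]
The choice $e^{-2A}=s\log(1/s)$ gives the lower bound in (iii).

Finally, $Z_I=\lim\int_I|d_x|M_x\,dh$ in probability. Changing finitely many $\chi_p$ alters $d_x$ by $O(1)$ and $M_x$ by a bounded factor. Since $W_x\to0$, the event $\{Z_I=0\}$ is a tail event. By (iii) its probability is less than $1$, so it is $0$.
\end{proof}

\end{document}
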